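\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\def\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem*{thm1}{Theorem~1}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Evaluating the modular polynomial in almost linear time]{Evaluating the classical modular polynomial\\in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11Y16; Secondary 11G05, 11G20}

\begin{abstract}
Given a prime $l$ and an element $j$ of a finite field $\F_q$, we compute the specialization $\Phi_l(j,Y)$ of the classical modular polynomial in expected time $O((l\log q)^{1+\varepsilon})$. The bound is unconditional, and optimal up to the~$\varepsilon$. Earlier bounds for arbitrary $j$ are at least quadratic in $l$. As corollaries, we compute $\Phi_l$ modulo any prime, and the isogenies used in Elkies' method, in time almost linear in the size of the output.
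\end{abstract}

\maketitle

\section{Introduction}

For a prime $l$, the classical modular polynomial $\Phi_l\in\Z[X,Y]$ is the equation that relates the $j$-invariants of $l$-isogenous elliptic curves. If $E$ is an elliptic curve over a field of characteristic different from $l$, then
\begin{equation}\label{eq:phi}
\Phi_l(j(E),Y)=\prod_C\bigl(Y-j(E/C)\bigr),
\end{equation}
where $C$ runs over the $l+1$ subgroups of $E$ of order $l$. Most applications, beginning with the Schoof--Elkies--Atkin algorithm \cite{Elkies,Schoof}, need only the univariate polynomial \eqref{eq:phi} over a finite field $\F_q$. It occupies about $l\log q$ bits, while $\Phi_l$ itself is far larger. Cohen \cite{Cohen} showed that the logarithmic height of $\Phi_l$ is $6l\log l+O(l)$, and Br\"oker and Sutherland \cite{BS} proved the explicit upper bound $6l\log l+18l$ in order to make computations of $\Phi_l$ rigorous.

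The size of $\Phi_l$ has so far governed the cost of computing \eqref{eq:phi}. The whole of $\Phi_l$ can be found in time $O(l^{3+\varepsilon})$; see \cite{Enge,BLS}, and \cite{KR} for an unconditional proof. Sutherland \cite{Sutherland} computes \eqref{eq:phi} directly, in much less space but still in time cubic in $l$. Over a prime field one can lift $j$ to an integer and compute $\Phi_l(j,Y)$ in $\Z[Y]$, where its size is quadratic in $l$. For algorithms with quadratic running time see \cite{CELMP,Kieffer,KR,Robert}. For supersingular $j\in\F_p$ there is a heuristic algorithm \cite{CELMP} that is almost linear in $l$, apart from an additive term of about $p^{1/4}$. To our knowledge, no bound below $l^2$ was known for arbitrary $j$. We obtain the optimal exponent.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a Las Vegas algorithm that, given a prime $l$, a finite field $\F_q$ and $j\in\F_q$, computes $\Phi_l(j,Y)$ in expected time $O((l\log q)^{1+\varepsilon})$.
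\end{theorem}

\noindent
Time is counted in bit operations on a random access machine, and $\F_q$ is given as $\F_p[x]/(f)$ with $f$ monic and irreducible. The implied constant depends only on $\varepsilon$. The theorem is asymptotic: we have not implemented the algorithm, and we do not claim that it is practical.

To prove Theorem~\ref{thm:main} we lift $E$ to characteristic zero and approximate the isogenous curves numerically, as Enge does \cite{Enge}, but to only about $l^\varepsilon\log p$ bits. This is much too little to determine the trace of a high power of an algebraic integer $\alpha$. We therefore reduce modulo $p$ \emph{before} taking traces: from a power of $\alpha$ we subtract $p$ times an algebraic integer, chosen so that all conjugates of the difference are of modest size. The main step, Proposition~\ref{prop:round}, finds such an algebraic integer in almost linear time. It builds it from Eisenstein series of very small levels, whose values tell the $l+1$ isogenous curves apart. That functions of higher level lead to smaller heights is familiar; for a single function of genus zero the gain is a constant factor \cite{EK}.

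Rounding in a lattice by rounding coordinates goes back to Babai \cite{Babai}. From Kedlaya and Umans \cite{KU} we take the replacement of high powers of one element by low powers of several, and the multimodular method for evaluating the resulting polynomials. The numerical and algebraic subroutines are collected in the appendix.

\section{Evaluating the polynomial}

We fix an integer $s\ge1$, to be chosen at the end in terms of $\varepsilon$. Implied constants may depend on $s$. The case $l=p$ is settled by Kronecker's congruence $\Phi_p\equiv(X^p-Y)(X-Y^p)\bmod p$, and finitely many $\Phi_l$ may be stored in a table. So we assume that $l\ne p$ and that $l$ is sufficiently large in terms of $s$. Write $q=p^d$ and put
$$
\beta=\bigl\lceil(2l)^{1/(2s)}\bigr\rceil,\qquad b=\beta^2,\qquad \LL=\log(ld),\qquad K=(pld)^{10},
$$
so that $2l\le b^s=O(l)$.

We call a quantity \emph{small} if it is at most $c\,b^{c_0}(\log(l\log q))^{c}$, where $c$ may depend on $s$ but $c_0$ is an absolute constant. A number of bits is \emph{moderate} if it is at most a small multiple of $\log p$; for example, $\log K$ is moderate. A computation is \emph{fast} if its expected time is at most a small multiple of $l\log q$. We shall show that computing $\Phi_l(j,Y)$ is fast. We use the standard quasi-linear algorithms for integers, polynomials and elementary functions \cite{BZ,GG}, so that arithmetic on $O(ld)$ numbers of moderate length is fast. The maximum norm, and the corresponding operator norm, are denoted by $\|\cdot\|$.

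Our first task is to lift $\F_q$ to a ring all of whose complex embeddings behave alike. Regard $f$ as a monic integer polynomial with coefficients in $[0,p)$, and set
$$
\tilde f=f+K(x^d-1)=f_0x^d+f_1x^{d-1}+\dots+f_d .
$$
If $x=\exp(2\pi i\nu/d+\eta)$ with $|\eta|=8p/K$, then $|K(x^d-1)|\ge4pd>|f(x)|$. By Rouch\'e's theorem the roots of $\tilde f$ are the distinct numbers
\begin{equation}\label{eq:roots}
\theta_\nu=\exp(2\pi i\nu/d+\eta_\nu),\qquad|\eta_\nu|<8p/K\qquad(0\le\nu<d).
\end{equation}
View $\theta=(\theta_\nu)$ as an element of the ring $\C^d$, let $I=\Z+\Z\theta+\dots+\Z\theta^{d-1}$, and define the rings
$$
R_0=\{a\in I:aI\subseteq I\},\qquad R=R_0\oplus iR_0\subset\C^d.
$$
Their elements are stored by their coordinates with respect to the powers of $\theta$. Since $f_0=K+1$ is prime to $p$, sending $\theta$ to $x$ gives a homomorphism from $R_0$ to $W=\Z_p[x]/(\tilde f)$, and $W/pW=\F_q$. When $q=p$ we simply have $R_0=\Z$. The construction is that of the order attached to a binary form \cite{BM}.

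\begin{lemma}\label{lem:base}
Let $P$ be moderate. Each of the following tasks takes time at most a small multiple of $\log q$.
\begin{enumerate}
\item[(a)] Lift an element of $\F_q$ to an element of $R_0$ of norm at most $K^2$.
\item[(b)] Given $v\in\C^d$ with $\|v\|\le2^P$, find $a\in R$ with $\|v-a\|\le K^2$.
\item[(c)] Approximate $a\in R$, with $\|a\|\le2^P$, to within $2^{-P}$ in $\C^d$; conversely, recover $a$ from an approximation with error at most $1/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le k<d$ let $w_k=f_0\theta^k+\dots+f_k$. Let $0\le n<d$. If $n+k<d$, then $w_k\theta^n\in I$. Otherwise
$$
w_k\theta^n=-\theta^{n+k-d}(f_{k+1}\theta^{d-k-1}+\dots+f_d)\in I .
$$
Thus $w_k\in R_0$, and $\|w_k\|\le2K$ by \eqref{eq:roots}. The matrix expressing the $w_k$ in powers of $\theta$ is triangular Toeplitz, with diagonal entries congruent to $1$ modulo $p$. So one division of power series over $\F_p$ writes an element of $\F_q$ as the image of $\sum\gamma_kw_k$ with $0\le\gamma_k<p$. This proves (a). For (b), compute the coordinates of $v$ in the basis $(w_k)$ by Lemma~\ref{lem:fft} of the appendix and round them to $\Z[i]$; this moves $v$ by at most $2Kd$. Part (c) follows from the same lemma, applied to the basis $(\theta^k)$.
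\end{proof}

Choose an elliptic curve $E/\F_q$ with invariant $j$, given by
\begin{equation}\label{eq:weier}
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6 .
\end{equation}
Lift its coefficients by Lemma~\ref{lem:base}(a), and then subtract $K^{12}$ from $a_4$. This gives a lift of $E$ to $R_0$, and hence $d$ complex curves $E_\nu$. After scaling $x$ and $y$ by $K^6$ and $K^9$, each of them has an equation within $O(1/K)$ of $y^2=x^3-x$. The period lattice of $dx/(2y+a_1x+a_3)$ on $E_\nu$ is therefore $\Omega_\nu\Lambda_\nu$, with
$$
\Lambda_\nu=\Z+\Z\tau_\nu,\qquad|\tau_\nu-i|\le1/10,\qquad|\Omega_\nu|\asymp K^{-3}.
$$
We identify $E_\nu$ with $\C/\Lambda_\nu$, so that $x(z)=\Omega_\nu^{-2}\wp(z;\Lambda_\nu)-b_2/12$. Here $b_2$, $b_4$, $c_4$ and $\Delta$ denote the usual quantities attached to a Weierstrass equation.

Let $\Sigma$ be the set of pairs $\sigma=(\nu,L)$ with $L$ a sublattice of index $l$ in $\Lambda_\nu$. The $l+1$ pairs with a given $\nu$ form a \emph{fiber}, and two distinct pairs in one fiber are \emph{neighbors}. To $\sigma$ corresponds the subgroup $C=l^{-1}L/\Lambda_\nu$ of $E_\nu$. V\'elu's equation \cite{Velu} for $E_\nu/C$ has period lattice $\Omega_\nu l^{-1}L$, and using this equation we set
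$$
A(\sigma)=l^{12}c_4(E_\nu/C)^3,\qquad B(\sigma)=l^{12}\Delta(E_\nu/C).
$$
Then $A/B$ is the $j$-invariant of the quotient.

Let $\mathcal R$ consist of the first $\lceil30\log l\rceil$ primes exceeding an absolute constant $r_0\ge3$, which is fixed in the proof of Lemma~\ref{lem:sep}. These primes are $O(\log^2l)$, and in particular less than $l$. For $r\in\mathcal R$ and $0\le e<(r^2-1)/2$, define
$$
g_{r,e}(\sigma)=(rl)^4\sum_{T}\bigl(r^2x(T)\bigr)^e\sum_{T'\in C}(6x^2+b_2x+b_4)(T+T'),
$$
where $T$ runs over the nonzero points of $E_\nu[r]$ up to sign.

We regard $\C^d$ as the subring of $\C^\Sigma$ of functions that are constant on fibers, and we let
$$
\OO=R[A,B,g_{r,e}]\subset\C^\Sigma
$$
be the $R$-algebra generated by $A$, $B$ and all the $g_{r,e}$. For $\alpha\in\C^\Sigma$, let $\Tr\alpha\in\C^d$ be the sum of $\alpha$ over each fiber, and let $\chi_\alpha\in\C^d[Y]$ be the product of $Y-\alpha(\sigma)$ over each fiber.

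\begin{lemma}\label{lem:integral}
For $\alpha\in\OO$ we have $\chi_\alpha\in R[Y]$, and hence $\Tr\alpha\in R$. If $\alpha=Q(A,B)$ for a polynomial $Q$ over $R_0$, then $\chi_\alpha\in R_0[Y]$, and its image in $\F_q[Y]$ is
$$
\prod_C\Bigl(Y-Q\bigl(l^{12}c_4(E/C)^3,\,l^{12}\Delta(E/C)\bigr)\Bigr),
$$
where $C$ runs over the subgroups of order $l$ of $E$.
\end{lemma}

\begin{proof}
Consider the generic curve \eqref{eq:weier} over the polynomial ring $S=\Z[a_1,\dots,a_6]$. If $T$ is a nonzero $n$-torsion point, then $n^2x(T)$ is integral over $S$, because the square of the $n$th division polynomial lies in $S[x]$ and has leading coefficient $n^2$. By V\'elu's formulas, $c_4^3$ and $\Delta$ of the quotient by $C$ are polynomials over $S$, of degree at most $6$, in the $x$-coordinates of the nonzero points of $C$. Thus the generic versions of $A$, $B$ and $g_{r,e}$ are Galois equivariant functions of $C$ whose values are integral over $S$.

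Let $Q$ be a polynomial in these functions with indeterminate coefficients. As $S$ is integrally closed, $\prod_C(Y-Q(C))$ is a polynomial over $S$ in $Y$ and the indeterminates. This identity specializes to any elliptic curve over an algebraically closed field in which the orders of the torsion points involved are invertible. Specializing it to the curves $E_\nu$, and for the last assertion also to $E$, proves the lemma.
\end{proof}

For $r\in\mathcal R$ and a nonzero class $u\in(\Z/r\Z)^2$, which we identify with $\Lambda_\nu/r\Lambda_\nu$ by means of the basis $1,\tau_\nu$, consider the Eisenstein series
$$
G_{r,u}(\nu,L)=\sum_{v\in L,\ v\equiv u\bmod r\Lambda_\nu}v^{-4}.
$$
Since $r\ne l$, the sum is over one coset of $rL$ in $L$. The function $6x^2+b_2x+b_4$ equals $\Omega_\nu^{-4}\wp''(z;\Lambda_\nu)=6\Omega_\nu^{-4}\sum_{v\in\Lambda_\nu}(z+v)^{-4}$, and therefore
\begin{equation}\label{eq:g}
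g_{r,e}(\sigma)=6(rl)^8\Omega_\nu^{-4}\sum_{\pm u\ne0}\bigl(r^2x(u/r)\bigr)^e\,G_{r,lu}(\sigma).
\end{equation}

We say that $\alpha\in\C^\Sigma$ is \emph{available} if $\|\alpha\|\le2^{P'}$ for some moderate $P'$, and we hold a description of $\alpha$ from which, for any moderate $P$, an approximation with error at most $2^{-P}$ can be computed fast. By Lemma~\ref{lem:elliptic} of the appendix, $A$, $B$ and the $g_{r,e}$ are available.

The next lemma shows that the Eisenstein series separate neighbors by a fixed proportion of their size. For $\sigma=(\nu,L)$, let $\rho(\sigma)$ be the length of a shortest nonzero vector of $L$, and let $\mu(\sigma)=\rho(\sigma)^{-4}$. We have $9/10\le\rho(\sigma)\le2\sqrt l$.

\begin{lemma}\label{lem:sep}
We have $|G_{r,u}(\sigma)|\le\frac{17}{16}\mu(\sigma)$ for all $r$, $u$ and $\sigma$. If $\sigma$ and $\sigma'$ are neighbors, then for some $r$ and $u$,
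$$
|G_{r,u}(\sigma)-G_{r,u}(\sigma')|\ge\tfrac34\max\bigl(\mu(\sigma),\mu(\sigma')\bigr).
$$
\end{lemma}

\begin{proof}
Write $\sigma=(\nu,L)$, $\rho=\rho(\sigma)$ and $\mu=\mu(\sigma)$. The points of a coset of $rL$ are at distance at least $r\rho$ from one another. At most one of them has length less than $r\rho/2$, and the sum of $|v|^{-4}$ over the others is at most an absolute constant times $(r\rho)^{-4}$. We fix $r_0$ so that this sum is at most $\mu/16$. The first claim follows.

Let $\sigma'=(\nu,L')$, and assume by symmetry that $\rho\le\rho(\sigma')$. Let $v$ be a shortest nonzero vector of $L$. It is too short to lie in $L\cap L'=l\Lambda_\nu$, so $v\notin L'$. By a packing argument there are at most $25$ vectors $w\in L'$ with $|w|\le2\rho$. For each of them, $v-w$ is a nonzero vector of $\Lambda_\nu$ of length at most $6\sqrt l$, so it lies in $r\Lambda_\nu$ for at most $\log l$ primes $r\in\mathcal R$. Hence there is an $r\in\mathcal R$ for which no such $w$ is congruent to $v$. Let $u$ be the class of $v$, which is nonzero because $v\notin rL$. Then $|G_{r,u}(\sigma)|\ge\mu-\mu/16$, while
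$$
|G_{r,u}(\sigma')|\le(2\rho)^{-4}+\mu(\sigma')/16\le\mu/8.\qedhere
$$
\end{proof}

The functions $G_{r,u}$ need not lie in $\OO$, but large multiples of them are close to $\OO$.

\begin{lemma}\label{lem:y}
A fast computation yields available elements $y_1,\dots,y_t\in\OO$, with $t=(\log l)^{O(1)}$, and positive integers $\lambda(\sigma)$ of moderate length, taking only $O(\log l)$ distinct values, such that for every $\sigma$ and each of its neighbors $\sigma'$,
$$
\max_n|y_n(\sigma)|\le\lambda(\sigma),\qquad\max_n|y_n(\sigma)-y_n(\sigma')|\ge\lambda(\sigma)/16 .
$$
\end{lemma}

\begin{proof}
For fixed $r$ and $\nu$, the equations \eqref{eq:g} form a Vandermonde system with nodes $r^2x(u/r)$. These are at most $K^7$ in absolute value. As $\tau_\nu$ lies in a fixed compact set, distinct values of $\wp(u/r;\Lambda_\nu)$ differ by $\gg r^{-2}$, so the nodes differ by at least $1$. Solving the system gives
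$$
G_{r,u}=\sum_e\gamma_{r,u,e}\,g_{r,e},\qquad\gamma_{r,u,e}\in\C^d,\quad\|\gamma_{r,u,e}\|\le K^{O(r^2)},
$$
and the $\gamma_{r,u,e}$ can be approximated fast. Let $H\ge l^3$ be an integer of moderate length with $H\ge l^3K^2\sum_{r,e}\|g_{r,e}\|$. Rounding each $H\gamma_{r,u,e}$ to $R$ by Lemma~\ref{lem:base}(b) produces an available $y_{r,u}\in\OO$ with
$$
\|y_{r,u}-HG_{r,u}\|\le Hl^{-3}\le H\min_\sigma\mu(\sigma)/16 .
$$
Let $y_1,\dots,y_t$ be the $y_{r,u}$, and let $\lambda(\sigma)$ be a power of $2$ between $2H\mu(\sigma)$ and $8H\mu(\sigma)$. The two inequalities follow from Lemma~\ref{lem:sep}.
\end{proof}

We now reduce the number of coordinates from $t$ to $s+1$. A \emph{chart} is a tuple $X=(x_0,\dots,x_s)$ of available elements of $\OO$ in which $x_0$ is a positive integer. Write $|X(\sigma)|$ for the Euclidean length of $X(\sigma)\in\C^{s+1}$, and put $\hat X(\sigma)=X(\sigma)/|X(\sigma)|$. Let $\langle\cdot,\cdot\rangle$ be the standard Hermitian product, linear in the first variable. Set
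$$
\xi_0=\frac1{128st\beta},\qquad\delta=\frac{\xi_0^2}{20}.
$$
A chart \emph{isolates} $\sigma$ if $|\langle\hat X(\sigma'),\hat X(\sigma)\rangle|\le1-\delta$ for every neighbor $\sigma'$ of $\sigma$.

\begin{lemma}\label{lem:charts}
A fast Las Vegas computation yields charts $X_1,\dots,X_J$, with $J=O(\LL^2)$, and a partition $\Sigma=\Sigma_1\sqcup\dots\sqcup\Sigma_J$ such that $X_\kappa$ isolates every element of $\Sigma_\kappa$.
\end{lemma}

\begin{proof}
Let $\lambda$ be one of the values in Lemma~\ref{lem:y}. Put $x_0=2st\beta\lambda$ and
$$
x_k=\sum_{n=1}^t\gamma_{kn}y_n\qquad(1\le k\le s),
$$
where the $\gamma_{kn}$ are drawn independently and uniformly from the $b$ Gaussian integers with real and imaginary parts in $[0,\beta)$. Write $\mathbf x=(x_1,\dots,x_s)$.

Suppose that $\lambda(\sigma)=\lambda$, so that $|\mathbf x(\sigma)|\le x_0$. Given a neighbor $\sigma'$, choose $n$ with $|y_n(\sigma)-y_n(\sigma')|\ge\lambda/16$. Whatever the other coefficients are, at most one value of $\gamma_{kn}$ makes $|x_k(\sigma)-x_k(\sigma')|<\lambda/32$. Hence $|\mathbf x(\sigma)-\mathbf x(\sigma')|<\lambda/32$ with probability at most $b^{-s}\le1/(2l)$. With probability at least $1/2$, all $l$ neighbors of $\sigma$ are therefore at distance at least $\lambda/32$.

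To test for this, round all the points $\mathbf x(\sigma')/\lambda\in\R^{2s}$ to a grid whose mesh depends only on $s$, moving each by at most $1/512$. Accept $\sigma$, with $\lambda(\sigma)=\lambda$, if no neighbor has its rounded point within $3/128$ of that of $\sigma$. After sorting, this takes $O(1)$ lookups for each $\sigma$. Each such $\sigma$ is accepted with probability at least $1/2$.

If $\sigma$ is accepted and $\sigma'$ is a neighbor, then $|\mathbf x(\sigma)-\mathbf x(\sigma')|\ge\lambda/64$. Write this distance as $\xi x_0$, so that $\xi\ge\xi_0$. In Lagrange's identity we keep only the minors involving $x_0$, and obtain
$$
1-|\langle\hat X(\sigma'),\hat X(\sigma)\rangle|^2\ge\frac{x_0^2\,|\mathbf x(\sigma)-\mathbf x(\sigma')|^2}{|X(\sigma)|^2|X(\sigma')|^2}\ge\frac{\xi^2}{2(1+(1+\xi)^2)}\ge\frac{\xi_0^2}{10},
$$
since the third expression increases with $\xi$. So the chart isolates $\sigma$.

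Draw $\lceil\log_2(2|\Sigma|)\rceil$ charts for each value $\lambda$. With probability at least $1/2$, every $\sigma$ is accepted for some chart, and we assign it to the first such chart. Otherwise we start again.
\end{proof}

Let $D=\lceil\LL^2/\delta\rceil$, and let $n_D$ be the number of monomials of degree $D$ in $s+1$ variables. As $1/\delta=O(t^2b)$, the degree $D$ is small. More precisely, $D\le b\,\LL^{O(1)}$, so that
\begin{equation}\label{eq:count}
n_D\le(D+1)^s\le l\,\LL^{O(1)}.
\end{equation}
A form of degree $D$ thus has hardly more coefficients than a fiber has points. Put $\Gamma=4n_D|\Sigma|$, and note that $\log\Gamma=O(\LL)$.

The values of a form of degree $D$ in a chart $X$ are naturally measured against $|X|^D$, and this scale changes greatly from one chart to another. The following elements let us put all charts on a common scale.

\begin{lemma}\label{lem:mult}
Given a chart $X$, a fast Las Vegas computation yields an available $z\in\OO$ such that $\hat z=z/|X|^D$ satisfies $\Gamma^{-1}\le|\hat z(\sigma)|\le\Gamma$ for all $\sigma\in\Sigma$.
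\end{lemma}

\begin{proof}
For a multi-index $e$ of degree $D$, let $m_e=\bigl\lceil\binom De^{1/2}\bigr\rceil$, where $\binom De$ is the multinomial coefficient. Take $z=\sum_e\gamma_em_eX^e$, with the $\gamma_e$ independent and uniform in $\{1,\dots,2|\Sigma|\}$. We have $\sum_e\binom De|\hat X(\sigma)^e|^2=1$. So $|m_e\hat X(\sigma)^e|$ is at most $2$ for every $e$, and at least $n_D^{-1/2}$ for some $e$. The first fact gives $|\hat z(\sigma)|\le\Gamma$. By the second, $|\hat z(\sigma)|<\frac12n_D^{-1/2}$ with probability at most $1/(2|\Sigma|)$.

With probability at least $1/2$ we therefore have $|\hat z|\ge\frac12n_D^{-1/2}\ge2/\Gamma$ on all of $\Sigma$. By \eqref{eq:count} and Lemma~\ref{lem:multipoint} of the appendix, applied to each fiber, $z$ is available. We approximate $\hat z$ to within $1/(2\Gamma)$, and draw again unless all the approximations have absolute value at least $3/(2\Gamma)$.
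\end{proof}

We run the computations of Lemmas~\ref{lem:y}, \ref{lem:charts} and \ref{lem:mult} once, writing $z_\kappa$ for the element attached to $X_\kappa$. Everything that follows is deterministic.

\begin{proposition}\label{prop:round}
There is a moderate $P_0$ with the following property. Given an available $v\in\C^\Sigma$, a fast computation yields an available $[v]\in\OO$ with
$$
\bigl\|v-[v]\bigr\|\le2^{P_0}.
$$
The number $P_0$ does not depend on $v$, and the stored description of $[v]$ does not refer to $v$.
\end{proposition}

\begin{proof}
Define a matrix $M$ indexed by $\Sigma\times\Sigma$ as follows. If $\sigma\in\Sigma_\kappa$ and $\sigma'$ lies in the fiber of $\sigma$, then
$$
M(\sigma',\sigma)=\frac{\hat z_\kappa(\sigma)}{\hat z_\kappa(\sigma')}\,\bigl\langle\hat X_\kappa(\sigma'),\hat X_\kappa(\sigma)\bigr\rangle^D.
$$
All other entries are zero. The diagonal entries are equal to $1$. Since $X_\kappa$ isolates $\sigma$, each other entry is at most $\Gamma^2(1-\delta)^D$ in absolute value. For $l$ large we thus have
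$$
\|M-1\|\le l\,\Gamma^2e^{-\LL^2}\le1/4 .
$$

For $w\in\C^\Sigma$, let $F_\kappa^w$ be the form of degree $D$ in $U=(U_0,\dots,U_s)$, with coefficients in $\C^d$, whose component at $\nu$ is
$$
\sum_\sigma w(\sigma)\hat z_\kappa(\sigma)\bigl\langle U,\hat X_\kappa(\sigma)\bigr\rangle^D=\sum_e\binom De\Bigl(\sum_\sigma w(\sigma)\hat z_\kappa(\sigma)\overline{\hat X_\kappa(\sigma)^e}\Bigr)U^e .
$$
Here $\sigma$ runs over the elements of $\Sigma_\kappa$ in the fiber $\nu$. By homogeneity,
\begin{equation}\label{eq:Mw}
Mw=\sum_{\kappa=1}^J\frac{F^w_\kappa(\hat X_\kappa)}{\hat z_\kappa}=\sum_{\kappa=1}^J\frac{F^w_\kappa(X_\kappa)}{z_\kappa}.
\end{equation}

We compute the $\hat X_\kappa$ and $\hat z_\kappa$ once, to the highest precision needed below, and truncate them as required. The coefficients of $F_\kappa^w$ come from weighted power sums, and the middle expression in \eqref{eq:Mw} then comes from multipoint evaluations. When $\|w\|\le2$, all numbers involved are at most $2^{O(D+\LL)}$ in absolute value. By Lemma~\ref{lem:multipoint} and \eqref{eq:count}, we can then find $Mw$ to within $2^{-P}$ in time at most a small multiple of $ldP$. This holds for every moderate $P\ge1$, even for $P$ much less than $\log p$. By Lemma~\ref{lem:solve}, applying $M^{-1}$ with moderate precision is fast.

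Let $Z=\prod_\kappa z_\kappa$ and $Z_\kappa=Z/z_\kappa$. These are available elements of $\OO$, and $|Z|\ge\Gamma^{-J}$ everywhere. For $w=M^{-1}(v/Z)$, equation \eqref{eq:Mw} becomes
$$
v=\sum_{\kappa=1}^JZ_\kappa F_\kappa^w(X_\kappa).
$$
We approximate $w$ well enough to obtain every coefficient of every $F_\kappa^w$ to within $1$, and we round these $Jn_D$ coefficients to $R$ by Lemma~\ref{lem:base}(b). This is fast, and it gives forms $F_\kappa$ over $R$. Put
$$
[v]=\sum_{\kappa=1}^JZ_\kappa F_\kappa(X_\kappa)\in\OO .
$$
We store the $F_\kappa$. Then $[v]$ is available, by Lemmas~\ref{lem:base}(c) and~\ref{lem:multipoint}. Finally,
$$
\bigl\|v-[v]\bigr\|\le2K^2n_D\sum_{\kappa=1}^J\|Z_\kappa\|\max_\sigma|X_\kappa(\sigma)|^D.
$$
The right-hand side is independent of $v$, and its logarithm is moderate because $J$ and $D$ are small.
\end{proof}

The proposition allows us to compute in $\OO$ modulo an integer, using representatives that are not unique but never grow. Let $m$ be the least power of $p$ greater than $l+1$, so that $m\le p(l+1)$.

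\begin{lemma}\label{lem:powers}
Given an available $\alpha\in\OO$, the following computations are fast.
\begin{enumerate}
\item[(a)] For all $1\le n\le l+1$, find an element of $R$, with coordinates of moderate length, that is congruent to $\Tr\alpha^n$ modulo $mR$.
\item[(b)] Given $Q\in R_0[Y]$ of degree at most $l$, with coefficients of norm at most $K^2$, find an available element of $\OO$ that is congruent to $Q(\alpha)$ modulo $m\OO$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\alpha_0,\dots,\alpha_{s-1}\in\OO$ by
$$
\alpha_0=\alpha-m[\alpha/m],\qquad\alpha_{k+1}=\alpha_k^b-m[\alpha_k^b/m].
$$
Then $\alpha_k\equiv\alpha^{b^k}\bmod m\OO$, and $\|\alpha_k\|\le2^{P_1}$ with $P_1=P_0+\log_2m$. To approximate $\alpha_{k+1}$ to $P$ bits, it suffices to approximate $\alpha_k$ and the stored element $[\alpha_k^b/m]$ to $P+O(bP_1)$ bits. The losses of precision at successive steps are thus added, not multiplied, and every vector rounded after the first has norm at most $2^{bP_1}$. It follows that the $\alpha_k$ are computed fast and are available, with an exponent $c_0$ that does not depend on $s$.

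Every $n\le l+1$ is less than $b^s$. If $e_0,\dots,e_{s-1}$ are its digits in base $b$, then
$$
\alpha^n\equiv\alpha^{(n)}:=\alpha_0^{e_0}\cdots\alpha_{s-1}^{e_{s-1}}\pmod{m\OO}.
$$
By Lemma~\ref{lem:integral}, $\Tr\alpha^{(n)}$ lies in $R$ and is congruent to $\Tr\alpha^n$ modulo $mR$. Its norm is at most $(l+1)2^{sbP_1}$. On each fiber, apply Lemma~\ref{lem:multipoint} in degree $sb$ to the points $(1,\alpha_0(\sigma),\dots,\alpha_{s-1}(\sigma))$. As $(sb)^s=O(l)$, this gives all the $\Tr\alpha^{(n)}$ to within $1/8$ by a fast computation, and Lemma~\ref{lem:base}(c) determines them exactly. This proves (a). For (b), write $Q=\sum Q_nY^n$ and take $\sum Q_n\alpha^{(n)}$, which is available by the same two lemmas.
\end{proof}

\begin{thm1}
For every $\varepsilon>0$ there is a Las Vegas algorithm that, given a prime $l$, a finite field $\F_q$ and $j\in\F_q$, computes $\Phi_l(j,Y)$ in expected time $O((l\log q)^{1+\varepsilon})$.
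\end{thm1}

\begin{proof}
Let $\alpha\in R_0[A,B]$, and suppose that we have an available $\alpha'\in\OO$ congruent to $\alpha$ modulo $m\OO$. By Lemma~\ref{lem:integral}, the power sums $\Tr\alpha^n$ of $\chi_\alpha$ lie in $R_0$, and they are congruent to those of $\chi_{\alpha'}$ modulo $mR$. We apply Lemma~\ref{lem:powers}(a) to $\alpha'$, project from $R=R_0\oplus iR_0$ to $R_0$, and map to $W/mW$. This gives the first $l+1$ power sums of $\chi_\alpha$ in $W/mW$. From them Lemma~\ref{lem:newton} of the appendix computes the image $\bar\chi_\alpha$ of $\chi_\alpha$ in $\F_q[Y]$. The whole procedure is fast, and we use it twice.

First take $\alpha=\alpha'=B$. By Lemma~\ref{lem:integral}, the roots of $\bar\chi_B$ are the elements $l^{12}\Delta(E/C)$, and these are nonzero. The polynomial
$$
\bar Q(Y)=\frac{1-\bar\chi_B(Y)/\bar\chi_B(0)}{Y}\in\F_q[Y]
$$
has degree $l$ and sends each root to its inverse. Lift it to $Q\in R_0[Y]$ by Lemma~\ref{lem:base}(a).

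Now take $\alpha=A\,Q(B)$. We get $\alpha'$ by multiplying $A$ by the element that Lemma~\ref{lem:powers}(b) provides for $Q(B)$. By Lemma~\ref{lem:integral} and \eqref{eq:phi},
$$
\bar\chi_\alpha(Y)=\prod_C\left(Y-\frac{c_4(E/C)^3}{\Delta(E/C)}\right)=\Phi_l(j,Y).
$$

The random choices in Lemmas~\ref{lem:charts} and~\ref{lem:mult} are checked before they are used, so the output is always correct. Since $b=O(l^{1/s})$, the expected time is
$$
O\bigl(l^{1+c_0/s}\log q\,(\log(l\log q))^{c}\bigr),
$$
with $c_0$ absolute and $c$ depending only on $s$. It remains to take $s>2c_0/\varepsilon$.
\end{proof}

Kunzweiler and Robert \cite{KR} compute $\Phi_l$ modulo an arbitrary prime $p$ in time $l^2(\log lp)^{O(1)}$ under the generalized Riemann hypothesis, and another approach is outlined in \cite{Robert}. Theorem~\ref{thm:main} gives an unconditional bound that is also almost linear in $\log p$.

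\begin{corollary}
For all primes $l$ and $p$, the polynomial $\Phi_l(X,Y)\bmod p$ can be computed in expected time $O((l^2\log p)^{1+\varepsilon})$.
\end{corollary}

\begin{proof}
Let $q$ be the least power of $p$ greater than $l+1$. If $q\ne p$, then $q=O(l^2)$, and $\F_q$ can be constructed in expected time $(\log l)^{O(1)}$. Compute $\Phi_l(j,Y)$ for $l+2$ values $j\in\F_q$, and interpolate each coefficient.
\end{proof}

\begin{corollary}\label{cor:isog}
Let $E/\F_q$ be an elliptic curve with invariant $j$. The roots of $\Phi_l(j,Y)$ in $\F_q$ can be found in expected time $O(l^{1+\varepsilon}(\log q)^{2+\varepsilon})$. If $p>8l$ and a simple root $j'\in\F_q$ is given, with $j,j'\notin\{0,1728\}$, then the corresponding $l$-isogeny from $E$ can be computed as a rational map in expected time $O((l\log q)^{1+\varepsilon})$.
\end{corollary}

\begin{proof}
The first claim follows from Theorem~\ref{thm:main} and standard root finding \cite[Ch.~14]{GG}. Elkies' formulas \cite[\S7]{Schoof} give the normalized equation of the isogenous curve in terms of $E$, $j'$ and the two first partial derivatives of $\Phi_l$ at $(j,j')$. As $\Phi_l$ is symmetric, these derivatives can be read off from $\Phi_l(j,Y)$ and $\Phi_l(j',Y)$. Given the two curves, the algorithm of \cite{BMSS} computes the normalized isogeny with $l(\log l)^{O(1)}$ field operations when $p>8l$.
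\end{proof}

\begin{remark}
For a fixed $E/\F_q$, Theorem~\ref{thm:main} computes the polynomials \eqref{eq:phi} for all $l=O(\log q)$ in expected time $O((\log q)^{3+\varepsilon})$. Their evaluation is thus no longer an asymptotic bottleneck of the Schoof--Elkies--Atkin algorithm. The heuristic exponent $4$ of that algorithm over prime fields is unchanged, because its Frobenius computations remain.
\end{remark}

\section{Appendix}

This appendix supplies the subroutines used above. They are variants of known methods, stated in the form we need. The first two lemmas use the notation of Section~2.

\begin{lemma}\label{lem:fft}
Define linear maps on $\C^d$ by $V\gamma=\sum_k\gamma_k\theta^k$ and $V'\gamma=K^{-1}\sum_k\gamma_kw_k$. Then $\|V^{-1}\|\le2$. For moderate $P$, each of $V$, $V'$ and their inverses can be applied to a vector of norm at most $2^P$, with error at most $2^{-P}$, in time at most a small multiple of $\log q$.
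\end{lemma}

\begin{proof}
Let $\mathcal F$ be the discrete Fourier transform of length $d$. Then $\|\mathcal F^{-1}\|=1$, and both $\mathcal F$ and $\mathcal F^{-1}$ can be applied in quasi-linear time \cite{BZ}. We have
\begin{equation}\label{eq:taylor}
(V\gamma)_\nu=\sum_{n\ge0}\frac{\eta_\nu^n}{n!}\,\mathcal F\bigl((k^n\gamma_k)_k\bigr)_\nu .
\end{equation}
By \eqref{eq:roots}, the $n$th term is at most $d\|\gamma\|K^{-n/2}$. So $O(1+P/\log K)$ terms suffice, and this number is small. The map $V'$ is the composite of $V$ and a Toeplitz matrix, which costs one more polynomial multiplication.

The entries of $V-\mathcal F$ and $V'-\mathcal F$ are $O(pd/K)$. Hence $1-\mathcal F^{-1}V$ and $1-\mathcal F^{-1}V'$ have norm at most $K^{-1/2}$. This gives the bound on $\|V^{-1}\|$, and it shows that a small number of terms of the Neumann series suffice for the inverses.

It remains to compute $(\eta_\nu)$. This vector is the fixed point of the map
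$$
\eta_\nu\longmapsto d^{-1}\log\bigl(1-f(e^{2\pi i\nu/d+\eta_\nu})/K\bigr),
$$
which sends the polydisc $\|\eta\|\le8p/K$ to itself and has Lipschitz constant at most $K^{-1/2}$ there. A small number of iterations suffice. Each is carried out by means of \eqref{eq:taylor}, which is valid on the whole polydisc.
\end{proof}

\begin{lemma}\label{lem:elliptic}
For moderate $P$, approximating all of the numbers $\Omega_\nu$, $\tau_\nu$, $x(u/r)$, $G_{r,u}(\sigma)$, $A(\sigma)$, $B(\sigma)$ and $g_{r,e}(\sigma)$ to within $2^{-P}$ is fast. Their absolute values are at most $2^{P'}$ for a moderate $P'$.
\end{lemma}

\begin{proof}
On the rescaled model of $E_\nu$, the points of order $2$ have $x$-coordinates within $O(1/K)$ of $0$ and $\pm1$. Newton's method and the arithmetic-geometric mean \cite{CT} give the periods in quasi-linear time.

By reducing a basis, write each $L$ and each $\Lambda_\nu$ as $\omega(\Z+\Z\tau)$, with $\tau$ in the standard fundamental domain and $9/10\le|\omega|\le2\sqrt l$. We have \eqref{eq:g}, the identity $\sum_v(z+v)^{-4}=\wp(z)^2-g_2/12$, and the relations $c_4=12g_2$ and $\Delta=g_2^3-27g_3^2$. These express the remaining numbers in terms of the scale factors and of $g_2(\tau)$, $g_3(\tau)$ and $\wp(z;\tau)$, where $z$ is a nonzero $r$-torsion point. Here $g_2$ and $g_3$ are $O(1)$, and $\wp(z;\tau)=O(r^2)$. This gives the bound on the absolute values. Only a small number of such values is needed for each $\sigma$, so it suffices to compute each to $n$ bits in time $n(r\log n)^{O(1)}$.

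We may assume that $|\operatorname{Re}z|\le1/2$ and $0\le\Im z\le\Im\tau/2$. If $\Im\tau\ge n$, then a bounded number of terms of the $q$-expansions suffice. Otherwise we use Labrande's theorem \cite{Labrande}: uniformly for such $z$ and $\tau$, the Jacobi functions $\vartheta_{00}$ and $\vartheta_{01}$ can be evaluated at $z$ and at $0$, to absolute precision $n$, in time $n(\log n)^{O(1)}$. The values $e_1,e_2,e_3$ of $\wp$ at $1/2$, $(1+\tau)/2$, $\tau/2$ have sum zero, and
$$
e_1-e_3=\pi^2\vartheta_{00}(0)^4,\quad e_1-e_2=\pi^2\vartheta_{01}(0)^4,\quad
\frac{\wp(z)-e_2}{\wp(z)-e_3}=\left(\frac{\vartheta_{00}(z)\vartheta_{01}(0)}{\vartheta_{01}(z)\vartheta_{00}(0)}\right)^2 .
$$
These formulas determine $g_2$, $g_3$ and $\wp(z)$. As $r$ is odd and $|e_2-e_3|\gg e^{-\pi\Im\tau}$, they lose only $O(\Im\tau+\log r)=O(n+\log r)$ bits of precision.
\end{proof}

The next lemma is the method of Kedlaya and Umans \cite{KU}, applied to rounded complex numbers. Numerical multipoint evaluation is studied in greater generality in \cite{GHHKS}.

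\begin{lemma}\label{lem:multipoint}
Let $F$ be a complex form of degree $D\ge1$ in $s+1$ variables, let $\xi_1,\dots,\xi_N\in\C^{s+1}$, and let $\omega_1,\dots,\omega_N\in\C$. Suppose that all coefficients, coordinates and weights are at most $2^P$ in absolute value, with $P\ge1$. Then the numbers
$$
F(\xi_k)\quad(1\le k\le N)\qquad\text{and}\qquad\sum_{k=1}^N\omega_k\xi_k^e\quad(|e|=D)
$$
can be computed to within $2^{-P}$, from approximations of the inputs to $O(DP+\log N)$ bits, in time
$$
(N+D^s)\,D^{c_0}P\,(\log(3NDP))^{O(1)},
$$
up to a constant factor depending on $s$, where $c_0$ is absolute.
\end{lemma}

\begin{proof}
Put $\ell=\log(3NDP)$. Rounding the inputs to $O(DP+\log N)$ bits changes the outputs by less than $2^{-P}$. After scaling by a power of $2$ the inputs are Gaussian integers, and we must compute Gaussian integers of $P'=O(D(DP+\log N))$ bits exactly.

By fast Chinese remaindering, it suffices to do this modulo the primes $p_1\equiv1\bmod4$ up to a bound that is $O(P')$. Since $\Z[i]/p_1\Z[i]\cong\F_{p_1}\times\F_{p_1}$, we are left with $O(P')$ instances of the problem over prime fields $\F_{p_1}$. Lift the inputs of such an instance to integers in $[0,p_1)$. The outputs are then integers of $O(D\ell)$ bits. A second round of Chinese remaindering reduces the instance to $O(D\ell)$ instances over prime fields $\F_{p_2}$ with $p_2=O(D\ell)$.

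Over $\F_{p_2}$, write each nonzero $\xi_k$ as a scalar times a point whose first nonzero coordinate is $1$. By homogeneity it suffices to treat these normalized points. They lie on $s+1$ grids $\F_{p_2}^n$ with $n\le s$. On each grid, $F$ is a polynomial of degree at most $D$ in each of $n$ variables. We evaluate it on the whole grid, one variable at a time, with $O((p_2+D)^{s+1})$ field operations, and then look up the required values. For the power sums, we add up the weights at each grid point and apply the transposed maps, again one variable at a time. Each instance over $\F_{p_2}$ thus takes time $(N+D^{s+1})\ell^{O(1)}$, and there are $O(P'D\ell)$ instances.
\end{proof}

\begin{lemma}\label{lem:solve}
Let $M$ be a linear map on $\C^n$ with $\|M-1\|\le1/4$, and let $P\ge1$ and $c\ge n$. Suppose that for $1\le P'\le P+O(1)$ we can apply $M$ to a vector of norm at most $2$, with error at most $2^{-P'}$, in time $cP'$. Then for $\|v\|\le1$ we can compute $M^{-1}v$ to within $2^{-P}$ in time $O(cP\log2P)$.
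\end{lemma}

\begin{proof}
We have $\|M\|\le5/4$ and $\|M^{-1}\|\le4/3$. For $P\le8$, a bounded number of terms of the Neumann series suffice. Otherwise let $k=\lceil P/2\rceil$, and recursively compute $w_1$ within $2^{-k}$ of $M^{-1}v$. Compute $v_1$ within $2^{-P-2}$ of $v-Mw_1$. Then $2^{k-1}v_1$ has norm at most $1$, and we recursively compute $w_2$ within $2^{-(P-k+2)}$ of $M^{-1}(2^{k-1}v_1)$. Now
$$
\|M^{-1}v-w_1-2^{1-k}w_2\|\le\tfrac43\,2^{-P-2}+2^{-P-1}<2^{-P}.
$$
The running time satisfies $T(P)\le2T(P/2+2)+O(cP)$, which gives the bound.
\end{proof}

Newton's identities involve divisions, so in small characteristic a little extra $p$-adic precision is needed; see \cite{BGPS}.

\begin{lemma}\label{lem:newton}
Let $W$ be the ring of integers of a finite unramified extension of $\mathbf Q_p$, let $\chi\in W[Y]$ be monic of degree $n\ge2$, and let $m>n$ be a power of $p$. From the first $n$ power sums of the roots of $\chi$, known modulo $m$, one can compute $\chi\bmod p$ at the cost of $n(\log n)^{O(1)}$ operations in $W/mW$.
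\end{lemma}

\begin{proof}
For $U\in1+TW[[T]]$, define $s_k(U)\in W$ by $-TU'/U=\sum_ks_k(U)T^k$, so that $\log U=-\sum_ks_k(U)T^k/k$. For $U=T^n\chi(1/T)$, the $s_k(U)$ are the power sums.

Suppose we have $U_0\in1+TW[T]$ with $U\equiv U_0\bmod(p,T^h)$; we start with $U_0=1$ and $h=1$. Then $U/U_0=(1+T^hV_1)(1+pTV_2)$ for some $V_1,V_2\in W[[T]]$. The logarithm of the second factor lies in $pW[[T]]$, and that of the first is $T^hV_1$ modulo $T^{2h}$. So for $h\le k<2h$, the coefficient of $T^k$ in $T^hV_1$ is congruent modulo $p$ to
$$
\bigl(s_k(U_0)-s_k(U)\bigr)/k .
$$
For $k\le n$ we have $m\in pkW$, so this residue is determined by the numerator modulo $m$. One division of power series gives the $s_k(U_0)$, and one multiplication then gives $U\equiv U_0(1+T^hV_1)$ modulo $(p,T^{\min(2h,n+1)})$. After $O(\log n)$ such steps we know $U\bmod p$.
\end{proof}

\end{document}
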